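\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Complex Limit Cycles in the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be a holomorphic foliation of $\CP^2$ without algebraic leaves.
We prove that if $\F$ has one complex limit cycle, then it has infinitely many homologically independent ones.
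The same conclusion holds if no singular point of $\F$ is dicritical, or if each singular point has a non-zero eigenvalue.
It also holds for every foliation of degree at least two whose singular points are complex hyperbolic, with or without algebraic leaves.
In particular, it holds for a generic foliation of $\CP^2$ of any degree at least two.
\end{abstract}

\section{Introduction}
Complex limit cycles go back to the work of Petrovski and Landis on Hilbert's 16th problem.
Yu.~Ilyashenko \cite{Il78} found that generic polynomial vector fields in $\C^2$ have infinitely many of them, independent in the homology of the leaves.
His proof relies on the invariant line at infinity.
A generic foliation of $\CP^2$ has no algebraic leaves, and the corresponding question for such foliations is stated as open by N.~Goncharuk and Yu.~Kudryashov \cite{GK}.
Their main theorem gives infinitely many independent limit cycles under two assumptions: there is a complex hyperbolic singular point, and one of its separatrices comes back to a linearization chart outside the two local separatrices.
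In this article we show that in $\CP^2$, in the absence of algebraic leaves, the second assumption can be dropped and the first one can be greatly relaxed.

Let $\F$ be a holomorphic foliation with isolated singularities of a complex surface $\M$.
Denote by $\M^\circ$ the set of its regular points; the leaves are subsets of $\M^\circ$.

\begin{definition}
A \emph{complex limit cycle} is a free homotopy class of loops $c$ on a leaf whose holonomy is not the identity.
The derivative $\mu(c)$ of the holonomy is the \emph{multiplier} of $c$.
The cycle is \emph{hyperbolic} if $|\mu(c)|\neq1$.
Limit cycles are \emph{homologically independent} if, for each leaf $L$, those that lie on $L$ have linearly independent classes in $H_1(L)$.
\end{definition}

\begin{definition}
A singular point is \emph{complex hyperbolic} if its eigenvalues are non-zero and have non-real ratio.
It is \emph{dicritical} if it has infinitely many local separatrices.
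\end{definition}

\begin{maintheorem}
Let $\F$ be a holomorphic foliation of $\CP^2$ without algebraic leaves.
Then $\F$ has infinitely many homologically independent complex limit cycles in each of the following cases:
\begin{itemize}
\item[(a)] $\F$ has no dicritical singular points;
\item[(b)] $\F$ has at least one complex limit cycle (for instance, it has a complex hyperbolic singular point);
\item[(c)] every singular point of $\F$ has a non-zero eigenvalue.
\end{itemize}
In case (a), the cycles can be chosen hyperbolic and inside the closure of any given leaf.
\end{maintheorem}

\begin{remark}
We do not know whether the absence of algebraic leaves alone is sufficient.
A counterexample would have trivial holonomy on every leaf, a dicritical point, and a point with nilpotent or zero linear part.
As in \cite{GK}, we do not claim that the cycles lie on different leaves.
In cases (b) and (c), they may differ by loops around punctures of one leaf.
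\end{remark}

Two steps of the proof work on every complex surface, compact or not.

\begin{definition}
A leaf $L$ is \emph{recurrent} if a point of $L$ is not isolated in $L\cap T$, where $T$ is a cross-section through this point.
A \emph{minimal set} is a non-empty union of leaves which is closed in $\M^\circ$ and in which every leaf is dense.
A \emph{transverse invariant measure} is a non-zero holonomy invariant family of locally finite positive measures on the cross-sections in $\M^\circ$.
\end{definition}

\begin{theorem}\label{thm:return}
If a recurrent leaf carries a hyperbolic limit cycle, then its closure contains infinitely many homologically independent hyperbolic limit cycles.
\end{theorem}

This includes the main theorem of \cite{GK}.
Indeed, a separatrix of a complex hyperbolic point carries a hyperbolic cycle, and all local leaves except the two separatrices accumulate on it.
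So a separatrix that comes back is recurrent.

\begin{theorem}\label{thm:alt}
Every minimal set contains infinitely many homologically independent hyperbolic limit cycles, or is the support of a transverse invariant measure.
\end{theorem}

For compact minimal sets in $\M^\circ$, the alternative between an invariant measure and hyperbolic holonomy is due to B.~Deroin and V.~Kleptsyn \cite{DK}, who use leafwise Brownian motion; see \cite{DKN} for real one-dimensional pseudogroups.
Our proof is elementary, and the minimal set may accumulate on arbitrary singularities.

\section{Corollaries of the Main Theorem concerning foliations of \texorpdfstring{$\C^2$ and $\CP^2$}{C2 and CP2}}

\subsection{Degree and affine structures}
The \emph{degree} $d$ of a foliation $\F$ of $\CP^2$ is the number of its tangencies with a generic line.
The class $\mathcal B_n$ of \cite{GK} corresponds to $d=n-1$.
The normal bundle is $N_\F=\cO(d+2)$, and there are $d^2+d+1$ singular points, counted with multiplicities.
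We refer to \cite{Br,IY} for these facts, for local normal forms, for reduction of singularities, and for the Camacho--Sad and Baum--Bott formulas.

Fix a rational $1$-form $\omega$ defining $\F$.
An \emph{affine structure} on an open subset of $\CP^2$, or of a blow-up of $\CP^2$, is a closed meromorphic $1$-form $\eta$ such that $d\omega=\eta\wedge\omega$.
A non-constant local first integral $\zeta$ defines the affine structure $\eta_\zeta=d\log(\omega/d\zeta)$, and $\eta_{a\zeta+b}=\eta_\zeta$.
The form $\eta_\zeta$ is also single-valued and meromorphic for some multivalued $\zeta$.
We shall use $\zeta=\Phi^\alpha$ and $\zeta=\log\Phi$, where $\Phi$ is a holomorphic first integral, and $\zeta=\log y-\lambda\log x$ in a chart where $\F$ is given by $x\partial_x+\lambda y\partial_y$.

\begin{lemma}\label{lem:affine}
Let $\eta$ be an affine structure on the whole of $\CP^2$.
For a local holomorphic form $\omega'$ with isolated zeros defining $\F$, put $\eta'=\eta+d\log(\omega'/\omega)$.
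The poles of the forms $\eta'$ make up invariant algebraic curves $C_j$, and the residues $r_j$ along them satisfy $\sum r_j\deg C_j=d+2$.
In particular, $\F$ has an algebraic leaf.
\end{lemma}
\begin{proof}
The poles and residues do not depend on $\omega'$, and $d\omega'=\eta'\wedge\omega'$.
In a flow box take $\omega'=dz$.
Then $\eta'=\varphi(z)\,dz$, so the poles are invariant.
The divisor of $\omega$ has degree $-(d+2)$, and the formula is the residue theorem for $\eta$ on a generic line.
\end{proof}

\subsection{Polynomial foliations of \texorpdfstring{$\CP^2$}{CP2}}
Infinitely many independent limit cycles were previously obtained for certain open sets of foliations of a given degree.
These include a set adjacent to foliations with an invariant line \cite{GKb} and, by \cite{GK}, open sets of foliations with dense leaves, such as those of F.~Loray and J.~Rebelo \cite{LR}.
However, density of leaves is not generic: it fails near the Jouanolou foliation, see A.~Alvarez and B.~Deroin \cite{AD} for $d=2$, and the preprint \cite{Ge} for all $d\geq2$.
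In another direction, C.~Bonatti, R.~Langevin and R.~Moussu \cite{BLM} found a hyperbolic limit cycle in any minimal set in $\CP^2$ that stays away from the singular points.

The next corollary settles the generic case under an explicit assumption.

\begin{corollary}\label{cor:hyp}
Let $\F$ be a foliation of $\CP^2$ of degree $d\geq2$ all of whose singular points are complex hyperbolic.
Then $\F$ has infinitely many homologically independent hyperbolic limit cycles.
\end{corollary}

The assumption holds outside a proper real algebraic subset of the space of foliations of degree $d$.
The bound on $d$ is sharp: for $d=1$, three leaves are cylinders and the others are simply connected.

\begin{proof}
By case (a) of the Main Theorem, we may assume that there are algebraic leaves.
Let $C$ be the union of their closures.
By the Camacho--Sad formula, each invariant curve passes through a singular point, where it consists of one or both separatrices.
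Hence $C$ is a nodal curve, and the holonomy group of each algebraic leaf contains a germ $f(z)=\nu z$, $0<|\nu|<1$, in a suitable coordinate $z$.

\emph{Case I: one of these groups is not abelian.}
We use the classical rescaling of a parabolic germ, cf.\ \cite{Il78,Na,LR}.
The group contains a commutator $g(z)=z+az^{k+1}+\dots$, $a\neq0$.
On a fixed disc,
\[
g_n(z):=f^{-n}\circ g\circ f^n(z)=z+a\nu^{nk}z^{k+1}+O(|\nu|^{n(k+1)}).
\]
Along a subsequence, the iterates $g_n^{N}$, $N=\lfloor t|\nu|^{-nk}\rfloor$, converge to the time $t>0$ map $\varphi_t$ of a field $bz^{k+1}\partial_z$, $b\neq0$.
This holds near any point whose trajectory stays in the disc up to time $t$.

Choose $m\geq1$ with $|\arg\nu^m|<\pi/(2k)$, and put $\kappa=\nu^{km}$.
In the variable $w=-1/(kbz^k)$, the maps $\varphi_t$ and $f^m$ become $w+t$ and $w/\kappa$.
Take $t$ large, and a point $z_0$ with $w(z_0)=w_0:=t/(\kappa-1)$.
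Its trajectory is the segment $[w_0,\kappa w_0]$, on which $|w|$ is large and $\arg w$ changes by less than $\pi/2$.
Hence $\varphi_t(z_0)=\nu^{-m}z_0$, and $f^m\circ\varphi_t$ fixes $z_0$ with multiplier $1/\kappa$.
So some $f^m\circ g_n^N$ has a hyperbolic fixed point $z_1\neq0$.
The leaf of $z_1$ is recurrent, since $g_j(z_1)\to z_1$ and $g_j(z_1)\neq z_1$ for large $j$.
Theorem~\ref{thm:return} applies.

\emph{Case II: all these groups are abelian.}
We show that this is impossible.
Each group commutes with its germ $f$, so it is linear in $z$.
Thus $\log z$ defines an affine structure along the leaf.
At a singular point, this structure agrees with the one given by $\log y-\lambda\log x$, because the linearizing coordinate of a hyperbolic germ is unique up to a factor.
We get an affine structure near $C$.
A meromorphic function on a connected neighborhood of a curve in $\CP^2$ is rational \cite{Ro}, so the structure extends to $\CP^2$.

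By Lemma~\ref{lem:affine}, the poles of $\eta'$ lie in $C$.
By construction, $\eta'$ has residue $1$ along each component of $C$, so $\deg C=d+2$.
At a singular point on $C$, both separatrices are poles of $\eta'$, so this point is a node of $C$.
At a singular point outside $C$, we would have $\eta'=dh$ with $h$ holomorphic.
Then $e^{-h}\omega'$ would be closed, but a complex hyperbolic point has no holomorphic first integral.
So all singular points are nodes of $C$, and $d^2+d+1\leq(d+2)(d+1)/2$.
This means $d\leq1$.
\end{proof}

\subsection{Polynomial foliations of \texorpdfstring{$\C^2$}{C2}}
For polynomial vector fields of degree $n\geq2$ in $\C^2$, the genericity assumptions of \cite{Il78,SRO,GKb} concern the monodromy group at infinity, and those of \cite{GK} exclude algebraic leaves in $\C^2$.
If the line at infinity is invariant, the extension to $\CP^2$ has degree $n$.
So Corollary~\ref{cor:hyp} gives another sufficient condition, which involves only the eigenvalues at the finite and infinite singular points.

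\subsection{Transverse invariant measures}
T.-C.~Dinh and N.~Sibony \cite[Problem 3.2]{DS} ask which foliations with non-hyperbolic singularities admit diffuse directed positive closed currents, that is, non-atomic transverse invariant measures.
J.~Rebelo \cite{Re} derives an algebraic leaf from an invariant current, provided that an auxiliary real foliation has a trajectory of infinite length in a minimal set in its support.
In the non-dicritical case in $\CP^2$, no such assumption is needed.

\begin{corollary}
If a foliation of $\CP^2$ without dicritical points has a transverse invariant measure, then it has an algebraic leaf.
\end{corollary}
\begin{proof}
Suppose it has none.
The leaf of an atom would be a closed submanifold of $\M^\circ$, hence algebraic by the Remmert--Stein and Chow theorems.
So there are no atoms.
By case (a) of the Main Theorem, the support contains a hyperbolic limit cycle.
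But a finite non-atomic measure invariant under a contracting germ vanishes near the fixed point.
\end{proof}

\section{A criterion for the homological independence of complex limit cycles}
The use of multipliers to prove independence comes from \cite{GKb,GK}, where the cycles have to be simple and pairwise disjoint.
The following criterion needs neither property.
Fix a complete Riemannian metric on $\M^\circ$, and denote length by $\ell$.
The leaves, with their intrinsic topology and metric, are complete.

\begin{proposition}\label{prop:indep}
Let $Y$ be a union of leaves, and let $c_n$ be non-constant leafwise loops in $Y$ such that
\begin{enumerate}
\item all $c_n$ lie in one compact subset of $\M^\circ$;
\item $\log|\mu(c_n)|\leq-\kappa\,\ell(c_n)$ for some $\kappa>0$ independent of $n$;
\item each compact subset of each leaf meets only finitely many $c_n$.
\end{enumerate}
Then $Y$ contains infinitely many homologically independent hyperbolic limit cycles.
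\end{proposition}
\begin{proof}
Suppose not.
Then only finitely many leaves $L\subset Y$ carry hyperbolic cycles.
For each of them, $\log|\mu|$ is a non-zero homomorphism $H_1(L)\to\R$, and the classes outside its kernel generate $H_1(L)$.
So $H_1(L)$ has finite rank, and $L$ is the union of a compact set and finitely many disjoint annuli.

Perturb $c_n$ inside its leaf so that it has finitely many self-intersections.
We can do this within distance $1$, at most doubling the length.
Split the result into simple loops.
Both $\ell$ and $\log|\mu|$ are additive, so one of these loops, $s_n$, satisfies
\begin{equation}\label{eq:simple}
\log|\mu(s_n)|\leq-\tfrac\kappa2\,\ell(s_n)<0.
\end{equation}
The loops $s_n$ still satisfy assumptions 1 and 3.
So for large $n$, $s_n$ is an essential simple loop in one of finitely many annuli.
Therefore $\mu(s_n)$ takes finitely many values, and $\ell(s_n)$ is bounded by \eqref{eq:simple}.

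Pass to a subsequence such that $\mu(s_n)$ is constant and $s_n$ converge uniformly to a leafwise loop $s$.
Let $h$ be the holonomy along $s$, with base point $q$.
For large $n$, the loop $s_n$ follows the same chain of flow boxes as $s$.
So it corresponds to a fixed point $q_n$ of $h$, with $q_n\to q$ and $h'(q_n)=\mu(s_n)$.
Thus $|h'(q)|<1$, the fixed point $q$ is isolated, and $q_n=q$ for large $n$.
Infinitely many $s_n$ then meet the plaque of $q$, contrary to assumption 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
The loops are built as in \cite{GK}.
Let $\alpha$ be a hyperbolic loop on a recurrent leaf $L$.
Choose its orientation and a coordinate $w$ on a cross-section $T$ so that its holonomy is $w\mapsto\nu w$, $|\nu|<1$, near the closed unit disc.
By recurrence, a path $\beta$ in $L$ joins $0$ to a point $a\in T$ with $0<|a|<1$.
Let $g$ be its holonomy.
Take a closed disc $D$ centered at $0$, so small that $g$ is univalent near $D$ and the sets $\nu^jg(D)$, $j\geq0$, are disjoint subsets of the unit disc.

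For large $n$, the map $\nu^ng$ is a contraction of $D$.
Its fixed point $p_n$ is the limit of the orbit of $0$, so $p_n\in\overline L$.
Let $c_n$ be the loop at $p_n$ made of one lift of $\beta$ and $n$ lifts of $\alpha$.
All these lifts lie in a fixed compact set and have length at most some constant $C$.
As $\mu(c_n)=\nu^ng'(p_n)$, assumptions 1 and 2 of Proposition~\ref{prop:indep} hold for large $n$.

Each point of $c_n$ is within leafwise distance $C$ of a point $\nu^jg(p_n)$, $0\leq j\leq n$.
These points are distinct for distinct pairs $(n,j)$, by the choice of $D$ and because $p_n\in\nu^ng(D)$.
The closed $C$-neighborhood of a compact subset of a leaf is compact in this leaf, so it meets the closed unit disc of $T$ in a finite set.
This gives assumption 3.
\end{proof}

\section{Proof of the Main Theorem}
In Section~\ref{sub:proof} we deduce the Main Theorem from Theorem~\ref{thm:alt} and three lemmas.
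Theorem~\ref{thm:alt} is proved in Section~\ref{sub:alt}, and the lemmas in Section~\ref{sub:lemmas}.

\subsection{Proof modulo technical lemmas}\label{sub:proof}
\begin{lemma}\label{lem:minimal}
If $\M$ is compact, then the closure of every leaf contains a minimal set.
\end{lemma}

Let $\F$ be a foliation of $\CP^2$ without algebraic leaves.
By Seidenberg's theorem, there is a composition $\pi\colon X\to\CP^2$ of blow-ups over the singular points such that $\G=\pi^*\F$ has the following properties.
\begin{itemize}
\item Each singular point of $\G$ is complex hyperbolic, a \emph{saddle} (negative ratio of eigenvalues), a \emph{node} (positive irrational ratio), or a \emph{saddle-node} (exactly one zero eigenvalue).
\item Each component $E_i$ of the exceptional divisor $E$ is either invariant or everywhere transverse to $\G$.
\end{itemize}
The transverse components are called \emph{dicritical}; they lie over dicritical points of $\F$.
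Recall that $E$ has normal crossings, its dual graph has no cycles, and its intersection form is negative definite.

For a line bundle $B$ and a closed $(1,1)$-current $\Theta$ with compact support, write $B\cdot\Theta=\int c_1(B)\wedge\Theta$.
Closed positive currents directed by a foliation correspond, on its regular part, to transverse invariant measures \cite{Su}.
In a flow box, such a current is the integral of the currents of integration over the plaques.

\begin{lemma}\label{lem:current}
Suppose that a minimal set $\Lambda$ of $\F$ supports a transverse invariant measure.
Then the closure $\Sigma$ of $\pi^{-1}(\Lambda)$ in $X$ is the support of a closed positive current $\Theta$ directed by $\G$, with no mass on analytic curves.
Moreover, $N_\G\cdot\Theta=0$, and $\Sigma$ meets a dicritical component.
\end{lemma}

\begin{lemma}\label{lem:positive}
Let $\Theta$ be a closed positive $(1,1)$-current with compact support on a connected complex surface, with no mass on analytic curves.
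Let $s\not\equiv0$ be a holomorphic section of a line bundle $B$.
\begin{itemize}
\item[(i)] For any point $p$ we have $B\cdot\Theta\geq\nu(\Theta,p)\operatorname{ord}_ps$, where $\nu(\Theta,p)$ is the Lelong number.
\item[(ii)] Suppose that $\Theta$ is directed by a foliation, and $s$ vanishes at a regular point of $\operatorname{supp}\Theta$ but not on its whole plaque. Then $B\cdot\Theta>0$.
\end{itemize}
\end{lemma}

\paragraph{Case (a).}
Take a minimal set in the closure of the given leaf.
There are no dicritical components, so by Lemma~\ref{lem:current} it supports no transverse invariant measure.
Theorem~\ref{thm:alt} provides the cycles.

\paragraph{Case (b).}
Let a leaf $L$ carry a limit cycle, and let $\Lambda\subset\overline L$ be a minimal set.
By Theorem~\ref{thm:alt}, we may assume that $\Lambda$ supports a transverse invariant measure.
Then $\Sigma$ meets a dicritical component $E_i$.
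The curve $E_i$ is a cross-section and the measure has no atoms, so $\Sigma\cap E_i$ is infinite.
The leaf $\tilde L$ of $\G$ that contains $L$ has $\Sigma$ in its closure, hence $\tilde L\cap E_i$ is infinite too.

Thus $L=\tilde L\setminus E$ is a surface with infinitely many punctures, and $H_1(L)$ has infinite rank.
The loops with non-identical holonomy form the complement of a proper subgroup of $\pi_1(L)$, so they generate $\pi_1(L)$.
Their classes span $H_1(L)$, and we can choose infinitely many independent ones.

\paragraph{Case (c).}
By (b), it is enough to find one limit cycle.
Suppose that there are none.

Let $\lambda_1,\lambda_2$ be the eigenvalues at a singular point, $|\lambda_1|\geq|\lambda_2|$, and put $\lambda=\lambda_2/\lambda_1$.
If $\lambda\neq1$, there is a smooth separatrix whose holonomy has multiplier $e^{2\pi i\lambda}$.
For $\lambda=0$ it is the strong separatrix of a saddle-node, whose holonomy is not the identity.
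If $\lambda=1$, the point is linearizable, and the separatrix of a Jordan block has non-identical holonomy.
Hence each singular point is either \emph{radial}, of the form $x\partial_x+y\partial_y$, or a saddle with $\lambda=-1$.

By the Baum--Bott formula, the sum of $(\lambda_1+\lambda_2)^2/(\lambda_1\lambda_2)$ over the singular points is $(d+2)^2$.
So $d=2k-2$ for an integer $k$, there are $k^2$ radial points, and the set $Z$ of saddles has $d^2+d+1-k^2=3(k-1)^2$ elements.
Take for $X$ the blow-up of the radial points.
Then $N_\G=A^{\otimes2}$, where $A=\pi^*\cO(k)\otimes\cO(-E)$.
By Theorem~\ref{thm:alt} and Lemma~\ref{lem:current}, a minimal set $\Lambda$ gives a current $\Theta$ with $A\cdot\Theta=0$.

We claim that $h^0(X,A)\geq2$.
Define $\F$ by a homogeneous vector field $V=(V_0,V_1,V_2)$ of degree $d$ on $\C^3$.
Adding a multiple of the radial field $R=(x_0,x_1,x_2)$, we make $\operatorname{div}V=0$.
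If $(1:0:0)$ is singular, then the affine field $(V_1-x_1V_0,\,V_2-x_2V_0)$ has trace $-(d+2)V_0$ at this point.
Therefore $V$ vanishes exactly over $Z$.
The saddles are non-degenerate, so the $V_j$ generate the ideal sheaf $\mathcal I_Z$.
We get an exact sequence
\[
0\to\mathcal E\to\cO(k-1)^{3}\xrightarrow{\ V\ }\mathcal I_Z(3k-3)\to0.
\]
The sheaf $\mathcal E$ is reflexive, hence a vector bundle, of rank $2$ and with trivial determinant.
We have
\[
\chi(\mathcal E)=\tfrac32k(k+1)-\tfrac12(3k-1)(3k-2)+3(k-1)^2=2.
\]
By Serre duality, $h^2(\mathcal E)=h^0(\mathcal E(-3))$.
If this number is zero, then $h^0(\mathcal E)\geq\chi(\mathcal E)=2$; otherwise $h^0(\mathcal E)\geq h^0(\cO(3))>2$.

A section of $\mathcal E$ is a triple $a$ of homogeneous polynomials of degree $k-1$ with $\sum a_jV_j=0$.
The polynomial $\sum a_jx_j$ vanishes at the radial points, where $V$ is a non-zero multiple of $R$, so it gives a section of $A$.
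If this polynomial is zero, then $a$ is proportional to the vector product $R\times V$.
The components of $R\times V$ have no common factor and have degree $d+1>k-1$, so $a=0$.
This proves the claim.

Some non-zero section of $A$ therefore vanishes at a point of $\Lambda$.
It does not vanish on the plaque of this point, as there are no algebraic leaves.
By Lemma~\ref{lem:positive}(ii), $A\cdot\Theta>0$, a contradiction.
\qed

\subsection{Proof of Theorem~\ref{thm:alt}}\label{sub:alt}
Let $\Lambda$ be a minimal set.
If one of its leaves is not recurrent, then $\Lambda$ has an isolated point on a cross-section, and all leaves of $\Lambda$ pass through this point.
In this case $\Lambda$ is a single closed leaf, and it supports the counting measure.
Otherwise, by Theorem~\ref{thm:return}, we may assume that $\Lambda$ has no hyperbolic limit cycles.
We shall construct an invariant measure, using a version of Pliss's hyperbolic times and a limiting procedure in the spirit of Patterson and Sullivan.

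Identify a cross-section $T$ with the unit disc so that $0\in\Lambda_T:=\Lambda\cap T$.
Choose univalent holonomy maps $g_1,g_2,\dots$ between open subsets of $T$, and open discs $D_i$ relatively compact in their domains, such that every holonomy germ of $T$ is the germ of some $g_i$ at a point of $D_i$.

Fix $m\geq1$, and put $\eps=1/m$.
For each symbol $s\in\{g_1^{\pm1},\dots,g_m^{\pm1}\}$, choose a continuous function $\chi_s\colon T\to[0,1]$ with compact support in the domain of $s$.
We require $\chi_{g_i}=1$ on $\overline{D_i}$ and $\chi_{g_i^{-1}}=1$ on $g_i(\overline{D_i})$.
For a word $w=(s_1,\dots,s_n)$ of length $|w|=n\geq0$, put
\[
a_w(x_0)=\prod_{j=1}^n\chi_{s_j}(x_{j-1})\,|s_j'(x_{j-1})|,\qquad x_j=s_j(x_{j-1}),
\]
and $a_w(x_0)=0$ if some $x_j$ is undefined.
These functions are continuous on $T$.

\paragraph{Step 1: the functions $e^{-\eps|w|/2}a_w$ are uniformly bounded on $\Lambda_T$.}
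Suppose not, and put $b_j=\log|(s_j\circ\dots\circ s_1)'(x_0)|-\eps j/2$.
Cutting words at the maximum of $b_j$, we find arbitrarily long words $w$ and points $x_0\in\Lambda_T$ such that $a_w(x_0)>0$ and $b_j\leq b_n$ for all $j\leq n=|w|$.
The inverse maps $h_j=s_{n-j+1}^{-1}\circ\dots\circ s_n^{-1}$ then satisfy $|h_j'(x_n)|\leq e^{-\eps j/2}$.

Take $\delta>0$ such that each $s^{-1}$ is defined on the $\delta$-disc around any point of $s(\operatorname{supp}\chi_s)$, and the modulus of its derivative varies there by a factor of at most $e^{\eps/4}$.
By induction on $j$, the map $h_j$ is defined on the disc $D(x_n,\delta)$, and $|h_j'|\leq e^{-\eps j/4}$ on this disc.

Along a subsequence of our words, $x_n\to x$ and $x_0\to y$, where $x,y\in\Lambda_T$.
By minimality, a holonomy map $\varphi$ defined near $y$ takes $y$ into $D(x,\delta/4)$.
For a long word of the subsequence, $\varphi\circ h_n$ maps $D(x,\delta/2)$ into $D(x,\delta/3)$.
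Its attracting fixed point is the limit of the orbit of $x$, so it lies in $\Lambda_T$.
This gives a hyperbolic limit cycle in $\Lambda$, a contradiction.

\paragraph{Step 2: an almost invariant metric.}
By Step 1, there is $N$ such that $e^{-\eps|w|}a_w<1$ on $\Lambda_T$ for $|w|>N$.
The function $\rho=\max_{|w|\leq N}e^{-\eps|w|}a_w\geq1$ is continuous on $T$, and on $\Lambda_T$ it equals the supremum over all words.
Hence $\rho(x)\geq e^{-\eps}\chi_s(x)|s'(x)|\rho(s(x))$ on $\Lambda_T$.
Applying this to $g_i$ and $g_i^{-1}$, we get
\begin{equation}\label{eq:metric}
e^{-\eps}\leq\frac{|g_i'(x)|\,\rho(g_i(x))}{\rho(x)}\leq e^{\eps},\qquad x\in\Lambda_T\cap\overline{D_i},\quad i\leq m.
\end{equation}

\paragraph{Step 3: the measure.}
Put $u=\rho\cdot\dist(\cdot,\Lambda_T)$ and $D_0=D(0,1/2)$.
For $r>0$, consider the measure with density $c_r\rho^2(u+r)^{-3}$, where $c_r$ is chosen so that $D_0$ has mass $1$.
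Since $u(z)=O(|z|)$, we have $c_r\to0$ as $r\to0$.
So these measures tend to zero on compact subsets of $T\setminus\Lambda_T$.

As $g_i$ is conformal and preserves $\Lambda_T$, it multiplies small distances to $\Lambda_T$ by $|g_i'|+o(1)$.
By \eqref{eq:metric}, on some neighborhood of $\Lambda_T\cap\overline{D_i}$ the map $g_i$ changes both $u$ and the metric $\rho|dz|$ by factors between $e^{-2\eps}$ and $e^{2\eps}$.
There it changes our measure by a factor between $e^{-10\eps}$ and $e^{10\eps}$, for every $r$.
Taking $r$ small, we obtain a measure $\tau_m$ with $\tau_m(D_0)=1$ and
\[
\tau_m(g_i(Y))\leq e^{10/m}\tau_m(Y)+\tfrac1m,\qquad
\tau_m(Y)\leq e^{10/m}\tau_m(g_i(Y))+\tfrac1m
\]
for all $i\leq m$ and all Borel sets $Y\subset D_i$.
We may also require that $\tau_m\to0$ on compact subsets of $T\setminus\Lambda_T$ as $m\to\infty$.

By minimality, each point of $\Lambda_T$ has a neighborhood $Y\subset D_i$ with $g_i(Y)\subset D_0$ for some $i$.
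So the measures $\tau_m$ are locally uniformly bounded.
A weak limit $\tau$ is supported in $\Lambda_T$, is holonomy invariant, and satisfies $\tau(\overline{D_0})\geq1$.
All leaves of $\Lambda$ meet $T$, so $\tau$ extends to a transverse invariant measure.
By minimality, its support is $\Lambda$.
\qed

\subsection{Proofs of technical lemmas}\label{sub:lemmas}
The first two proofs are standard.

\begin{proof}[Proof of Lemma~\ref{lem:minimal}]
Surround the singular points by small disjoint open balls, such that $\F$ is given by a holomorphic vector field near the closure of each ball.
A solution that never leaves a ball is defined for all complex times, so it is constant by Liouville's theorem.
Thus every leaf meets the compact complement of the balls.
Zorn's lemma now applies to the non-empty closed unions of leaves inside the closure of a given leaf.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
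Let $c$ be the Chern form of a Hermitian metric on $B$, and let $\nabla$ be the Chern connection.
The form
\[
\theta_\eps=\frac{|s|^2}{|s|^2+\eps}\,c+\frac i{2\pi}\partial\bar\partial\log(|s|^2+\eps)
=\frac i{2\pi}\,\frac{\eps\,\langle\nabla s,\nabla s\rangle}{(|s|^2+\eps)^2}
\]
is non-negative.
By Stokes' theorem and dominated convergence, $\int\theta_\eps\wedge\Theta\to B\cdot\Theta$ as $\eps\to0$.
Hence $B\cdot\Theta\geq0$.

For (i), let $\sigma$ be the blow-up of $p$, with exceptional curve $E_p$, and put $\nu=\nu(\Theta,p)$, $m=\operatorname{ord}_ps$.
The current $\sigma^*\Theta-\nu[E_p]$ is positive and has no mass on curves.
The bundle $\sigma^*B\otimes\cO(-mE_p)$ has a non-zero section.
Their intersection number $B\cdot\Theta-m\nu$ is therefore non-negative.

In (ii), the section $s$ has an isolated zero on every plaque close to the given one.
On such a plaque, $\theta_\eps$ converges weakly to the divisor of zeros of $s$.
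These plaques have positive transverse measure, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:current}]
Steps 2, 3 and 7 below are close to known arguments, see \cite{Br99,Re}.
The main work is to exclude nodes, in Steps 4--6.

\paragraph{Step 1: the current.}
The measure has no atoms, since the leaf of an atom would be closed, hence algebraic.
It defines a closed positive current on $\CP^2$ minus a finite set, which extends to $\CP^2$ by \cite{Ha}.
Pull this current back to $X$ using local potentials, and remove the part carried by $E$.
The result $\Theta$ is closed and positive \cite[Chapter III]{De}, and is directed by $\G$.
Its support is $\Sigma$, which is connected because it is the closure of a leaf.

The transverse measure $\tau$ of $\Theta$ is locally finite and non-atomic on all cross-sections of $\G$, including those that meet $E$.
So $\Theta$ has no mass on local analytic curves, and $\Sigma$ has no isolated points on cross-sections.

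\paragraph{Step 2: $\Sigma$ contains no complex hyperbolic points and no saddle-nodes.}
By the normal forms of Poincar\'e and Dulac, near such a point $\G$ is given by
\[
v=a(x)\partial_x+b(x,y)\partial_y,\qquad b_y(0,0)=1,
\]
where $a(x)=\lambda x$, $\lambda\notin\R$, or $a(x)=x^{k+1}$, $k\geq1$.
The holonomy of $\{x=0\}$ is either hyperbolic, or tangent to the identity and not identical.
In both cases, each small $x\neq0$ has a neighborhood whose forward or backward iterates shrink to $0$.
So $\tau$ vanishes near $0$.
Thus for small $\delta>0$ there is $\eps>0$ such that $\Sigma$ misses $\{|x|<2\eps,\ |y|=\delta\}$.

For $0<|x_0|<\eps$, choose $\theta$, $|\theta|<\pi/2$, so that the solution of $\dot x=e^{i\theta}a(x)$, $x(0)=x_0$, satisfies $|x(t)|\leq2|x_0|$ for $t\geq0$.
In the first case, take a fixed $\theta$ with $\operatorname{Re}(e^{i\theta}\lambda)<0$.
In the second case $x^{-k}=x_0^{-k}-ke^{i\theta}t$, and one of the values $\theta=\pm\pi/4$ works.
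If $\delta$ and $\eps$ are small, then $\operatorname{Re}(e^{i\theta}b_y)$ is bounded below by a positive constant.
So any two real trajectories of $e^{i\theta}v$ starting on the cross-section $\{x=x_0,\ |y|<\delta\}$ diverge exponentially until one of them reaches $|y|=\delta$.
Hence $\Sigma$ has at most one point on this cross-section, and by Step 1 it has none.
Thus $\Theta=0$ near the singular point.

\paragraph{Step 3: saddles.}
\emph{If $p\in\Sigma$ is a saddle, then both its separatrices lie in $\Sigma$, and the mass of $\Theta$ in the ball of radius $r$ around $p$ is $o(r^2)$.}

In the closed unit bidisc of suitable coordinates, $\G$ is given by $x\partial_x+yb(x,y)\partial_y$, with $b$ close to a negative constant.
Along a leaf, moving $x$ radially outwards decreases $|y|$, and vice versa.
The set $\Sigma$ has points off the axes arbitrarily close to $p$.
Moving them to $|x|=1$ and to $|y|=1$, we see that both axes lie in $\Sigma$.

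The same holonomy embeds the slice $\{x\}\times\{|y|\leq r\}$ into $\{x/|x|\}\times\{|y|\leq r\}$.
Since $\tau$ has no atoms, the measure of these slices tends to $0$ as $r\to0$, uniformly in $x\neq0$.
In the region $|y|\leq|x|\leq r$, the slopes of the leaves are bounded.
So the mass of $\Theta$ in this region is at most a constant times the integral of the measures of the slices over the disc $|x|\leq r$, which is $o(r^2)$.
The region $|x|\leq|y|\leq r$ is symmetric.

\paragraph{Step 4: a node gives a symmetry of the measure.}
In Steps 4--6 we suppose that $\Sigma$ contains a node, and reach a contradiction.

Let $\Sigma'$ be the set of regular points of $\Sigma$ outside the invariant components of $E$.
Every leaf of $\Sigma'$ is dense in $\Sigma$.
For $q\in\Sigma'$, let $\mathfrak g_q$ be the set of germs at $q$ of holomorphic vector fields on a cross-section whose real flows preserve $\tau$.
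It is a real vector space, defined by the linear equation $\operatorname{div}(\xi\tau)=0$.
Holonomy maps identify these spaces.

Near a node, $\G$ is given by $x\partial_x+\lambda y\partial_y$, with $\lambda>0$ irrational.
On the cross-sections $x=\mathrm{const}$, the measure is invariant under $y\mapsto e^{2\pi i\lambda}y$, hence under the flow of $iy\partial_y$.
So some $\mathfrak g_q$ contains a field that does not vanish at $q$.
By density of the leaves, this holds for all $q\in\Sigma'$.
We claim that $\dim_\R\mathfrak g_q=1$ for all $q\in\Sigma'$.

Suppose that two fields of some $\mathfrak g_q$ are $\R$-independent at $q$.
The two divergence equations express $\nabla\tau$ as a smooth vector function times $\tau$.
So $\tau$ has a smooth positive density near $q$, and is the area form of a conformal metric.
The two flows preserve this metric, hence its curvature is constant.
By density of the leaves, the same is true near all points of $\Sigma'$, with the same curvature.
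Then $\Lambda$ is open and closed in $\M^\circ$, so $\Lambda=\M^\circ$.
Local isometries to the sphere, the plane or the disc are local first integrals, and they differ by M\"obius maps.
As $\M^\circ$ is simply connected, we get a non-constant first integral $\M^\circ\to\CP^1$.
By Levi's extension theorem it is rational, which is impossible.

Now let $\partial_z$ and $f\partial_z$ belong to $\mathfrak g_q$.
By the previous paragraph, $f$ is real on $\operatorname{supp}\tau$.
Since $\tau$ is invariant under real translations, the equation for $f\partial_z$ reduces to $(\operatorname{Re}f')\tau=0$.
The support contains a horizontal segment through $q$, on which $f$ is real and $\operatorname{Re}f'=0$.
So $f$ is a real constant, and the claim follows.

Call a germ of first integral at $q\in\Sigma'$ \emph{distinguished} if its derivative along a generator of $\mathfrak g_q$ is a non-zero constant.
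Such germs are preserved by holonomy and are unique up to affine maps.
So they define a germ of affine structure $\eta_q$.

\paragraph{Step 5: the germs $\eta_q$ extend to a neighborhood of $\Sigma$.}
Call a leaf $L\subset\Sigma$ of $\G$ \emph{good} if there are $\alpha>0$ and a coordinate $t$ on a cross-section, centered at a point of $L$, such that $t^\alpha$ is distinguished at all points of $\Sigma'$ with small $t\neq0$.
This does not depend on the point of $L$.
The leaves in $\Sigma'$ are good, with $\alpha=1$.

Let a good leaf contain a punctured separatrix of a singular point $p$, and let $h$ be its holonomy around $p$.
By Step 2, $p$ is a saddle or a node, so $|h'(0)|=1$.
Near a point of $\Sigma'$ we have $h(t)^\alpha=at^\alpha+b$.
Continuing this identity along a radius to $t=0$, we get $b=0$, so $h$ is a rotation in the coordinate $t$.
If this rotation were irrational, then $\log t$ would be distinguished, but it is not an affine function of $t^\alpha$.
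Hence $h$ has finite order $n$, and $p$ is a saddle.

By the Mattei--Moussu theorem \cite{MM}, a saddle whose holonomy has finite order is linearizable.
So there is a first integral $F=x^ly^n$, our separatrix being $\{y=0\}$.
On a cross-section $x=\mathrm{const}$, the $h$-invariant function $t^n$ equals $\phi(F)$ for an invertible germ $\phi$.
Put $\Phi=\phi\circ F$ near $p$.
Every point near $p$ off the axes is joined to this cross-section inside a local leaf.
So $\Phi^{\alpha/n}$ is distinguished at all points of $\Sigma'$ near $p$ off the axes.
On a cross-section to $\{x=0\}$, the function $\Phi$ is the $l$-th power of a coordinate.
Therefore the leaf of the other separatrix is good as well.

We claim that all leaves in $\Sigma$ are good; the argument follows the Camacho--Sad method.
A leaf that is not good lies in an invariant component of $E$.
Let $E_j$, $j\in J$, be all invariant components that can be reached from it through saddles.
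By Step 3 and the previous paragraph, they lie in $\Sigma$ and their leaves are not good.
For the same reason, both separatrices of each saddle on these curves lie in $\bigcup_{j\in J}E_j$.
All other singular points on these curves are nodes, whose Camacho--Sad indices are positive.

The two indices of a saddle are negative and have product $1$.
Our curves form a tree, so there are weights $m_j>0$ such that the index of $E_j$ at a saddle $E_j\cap E_i$ is $-m_i/m_j$.
The self-intersection of $E_j$ is the sum of its indices.
Hence the real divisor $Q=\sum_{j\in J}m_jE_j$ satisfies
\[
Q\cdot E_j=m_j\cdot(\text{sum of the indices of $E_j$ at the nodes})\geq0,\qquad j\in J.
\]
Thus $Q^2\geq0$, contrary to negative definiteness.
The claim follows.

Now each point of $\Sigma$ has a neighborhood with an affine structure whose germ is $\eta_q$ at all $q\in\Sigma'$ outside at most two curves.
It is given by $t^\alpha$ at a regular point, by $\Phi^{\alpha/n}$ at a saddle, and by $\log y-\lambda\log x$ at a node.
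Such points $q$ are dense in $\Sigma$.
By the identity theorem, two of these structures agree near each point of $\Sigma$ where both are defined.
So they glue to an affine structure $\eta$ on a connected neighborhood $W$ of the compact set $\Sigma$.

\paragraph{Step 6: $\Sigma$ contains no nodes.}
Let $p\in\Sigma$ be a node; we may assume $\lambda>1$.
The slices $\{x\}\times\{|y|\leq C|x|^\lambda\}$, with $x\neq0$ small, are identified by holonomy, and their common measure is positive for large $C$.
So the mass of $\Theta$ in the ball of radius $r$ around $p$ is at least a positive constant times $r^2$, that is, $\nu(\Theta,p)>0$.

We use Siegel's dimension count to show that each meromorphic function $f$ on $W$ is algebraic over $K=\C(u_1,u_2)$, where $u_1,u_2$ are affine coordinates on $\CP^2$.
The functions $1,u_1,u_2,f$ can be regarded as holomorphic sections of one line bundle $B$ on $W$.
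If $f$ is transcendental, then the polynomials in $u_1,u_2,f$ of degree at most $k$ give $\binom{k+3}3$ independent sections of $B^{\otimes k}$.
By Lemma~\ref{lem:positive}(i), a non-zero section of $B^{\otimes k}$ has order at most $k\,(B\cdot\Theta)/\nu(\Theta,p)$ at $p$.
So the space of sections has dimension $O(k^2)$, a contradiction.

Thus $\eta=f_1du_1+f_2du_2$, with $f_1,f_2$ in a finite extension $K'$ of $K$.
The equations $d\eta=0$ and $d\omega=\eta\wedge\omega$ are affine over $K$ in $f_1,f_2$ and their derivatives, and the trace $K'\to K$ commutes with derivations.
Replacing $f_j$ by $\operatorname{Tr}f_j/[K':K]$, we obtain an affine structure on $\CP^2$.
By Lemma~\ref{lem:affine}, $\F$ has an algebraic leaf.
This contradiction shows that all singular points in $\Sigma$ are saddles.

\paragraph{Step 7: intersection numbers.}
Let $B$ be $N_\G^*$, or $\cO(-E_i)$ for an invariant component $E_i$.
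On the regular part of $X$, this bundle has local frames $e$ whose transition functions are constant on the plaques.
In a flow box with transverse coordinate $z$, take $e=dz$ in the first case.
In the second case, take $e=z$ if $E_i=\{z=0\}$, and $e=1$ away from $E_i$.
Fix a Hermitian metric on $B$.
The restrictions of $d^c\log|e|$ to the leaves define a global leafwise $1$-form $\beta$.
Up to a constant factor, $d\beta$ is the restriction of the Chern form to the leaves.

Near a saddle $p$, let $v$ generate $\G$, and let $\psi$ be a local equation of $E_i$.
Write $e=\phi e_0$, where $e_0$ is the holomorphic frame $\iota_v(dx\wedge dy)$ or $\psi$, respectively.
Then $v(\log\phi)$ equals $-\operatorname{div}v$ or $-v(\psi)/\psi$, which is holomorphic.
Hence $|\beta|=O(1/|v|)=O(1/\dist(\cdot,p))$.

Let $\chi_r$ be a cutoff function that vanishes within distance $r$ of the saddles in $\Sigma$, equals $1$ beyond distance $2r$, and satisfies $|d\chi_r|=O(1/r)$.
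By Stokes' theorem and Step 3,
\[
\int\chi_r\,d\beta\wedge\Theta=-\int d\chi_r\wedge\beta\wedge\Theta=O(r^{-2})\,o(r^2)\to0\qquad(r\to0).
\]
So $N_\G\cdot\Theta=0$, and $\cO(E_i)\cdot\Theta=0$ for all invariant $E_i$.

Finally, $\pi^*\cO(d+2)=N_\G\otimes\cO(\sum a_iE_i)$ for some integers $a_i$, and $\pi^*\cO(d+2)\cdot\Theta>0$.
Hence $\cO(E_i)\cdot\Theta\neq0$ for some dicritical component $E_i$, and this component meets $\Sigma$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} A.~Alvarez, B.~Deroin, Stabilit\'e structurelle du feuilletage de Jouanolou de degr\'e 2, \emph{Publ. Math. IH\'ES} 141 (2025).
\bibitem{BLM} C.~Bonatti, R.~Langevin, R.~Moussu, Feuilletages de $\CP(n)$: de l'holonomie hyperbolique pour les minimaux exceptionnels, \emph{Publ. Math. IH\'ES} 75 (1992).
\bibitem{Br99} M.~Brunella, Courbes enti\`eres et feuilletages holomorphes, \emph{Enseign. Math.} 45 (1999).
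\bibitem{Br} M.~Brunella, \emph{Birational Geometry of Foliations}, IMPA Monographs 1, Springer, 2015.
\bibitem{De} J.-P.~Demailly, \emph{Complex Analytic and Differential Geometry}, online book.
\bibitem{DK} B.~Deroin, V.~Kleptsyn, Random conformal dynamical systems, \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem{DKN} B.~Deroin, V.~Kleptsyn, A.~Navas, Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire, \emph{Acta Math.} 199 (2007).
\bibitem{DS} T.-C.~Dinh, N.~Sibony, Some open problems on holomorphic foliation theory, arXiv:1807.05640.
\bibitem{Ge} S.~Gehlawat, Structural stability of the Jouanolou foliations in every degree, arXiv:2609.35597.
\bibitem{GKb} N.~Goncharuk, Yu.~Kudryashov, Bounded limit cycles of polynomial foliations of $\C^2$, \emph{Bull. Braz. Math. Soc.} 48 (2017).
\bibitem{GK} N.~Goncharuk, Yu.~Kudryashov, Cheap complex limit cycles, arXiv:1702.00897.
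\bibitem{Ha} R.~Harvey, Removable singularities for positive currents, \emph{Amer. J. Math.} 96 (1974).
\bibitem{Il78} Yu.~Ilyashenko, Topology of phase portraits of analytic differential equations on a complex projective plane, \emph{Trudy Sem. Petrovsk.} 4 (1978).
\bibitem{IY} Yu.~Ilyashenko, S.~Yakovenko, \emph{Lectures on Analytic Differential Equations}, Grad. Stud. Math. 86, AMS, 2008.
\bibitem{LR} F.~Loray, J.~Rebelo, Minimal, rigid foliations by curves on $\CP^n$, \emph{J. Eur. Math. Soc.} 5 (2003).
\bibitem{MM} J.-F.~Mattei, R.~Moussu, Holonomie et int\'egrales premi\`eres, \emph{Ann. Sci. \'Ecole Norm. Sup.} 13 (1980).
\bibitem{Na} I.~Nakai, Separatrices for non solvable dynamics on $\C,0$, \emph{Ann. Inst. Fourier} 44 (1994).
\bibitem{Re} J.~Rebelo, On closed currents invariant by holomorphic foliations, I, arXiv:1202.0991.
\bibitem{Ro} H.~Rossi, Continuation of subvarieties of projective varieties, \emph{Amer. J. Math.} 91 (1969).
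\bibitem{SRO} A.~Shcherbakov, E.~Rosales-Gonz\'alez, L.~Ortiz-Bobadilla, Countable set of limit cycles for the equation $dw/dz=P_n(z,w)/Q_n(z,w)$, \emph{J. Dynam. Control Systems} 4 (1998).
\bibitem{Su} D.~Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976).
\end{thebibliography}
\end{document}
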